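\documentclass[oneside,english]{amsart}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Unitary Equivalence Modulo Operators of Finite Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify self-adjoint and unitary operators up to unitary equivalence modulo operators of finite rank. We also determine the least possible rank from the spectral data with an error of at most three, and we show that this error does occur. The proof constructs products of Herglotz functions whose zeros and poles are prescribed everywhere on the boundary, the essential spectrum included.
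\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a Herglotz function, that is, an analytic function on the upper half-plane with nonnegative imaginary part. On an interval where $f$ is real and meromorphic, its zeros and poles are interlaced. Bercovici and Timotin \cite[Section 6]{BT}, extending work of Kre\u\i n and of Chalendar, Gorkin, and Partington \cite{CGP}, proved a converse: two discrete sets interlaced in the complement of a closed set $Y$ are the zeros and poles of some Herglotz function outside $Y$. The behavior on $Y$ itself is not prescribed, and the Nevanlinna measures of $f$ and $-1/f$ may well charge $Y$. These two measures are spectral measures of a self-adjoint operator and of one of its rank one perturbations. Prescribing them completely, up to equivalence, is therefore the first case of the following question. When can two given operators be realized on the same space so that their difference has finite rank, and how small can this rank be?

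For larger ideals the answers are classical. By the theorem of Weyl and von Neumann, two bounded self-adjoint operators are unitarily equivalent modulo the compact operators precisely when they have the same essential spectrum. Carey and Pincus \cite{CP} found the corresponding classification modulo the trace class. The rank one question, called the problem of two spectra, was studied by Poltoratski. He considered pure point operators in \cite{P1}. In \cite{P2} he proved that two cyclic operators with singular, mutually singular spectral measures are equivalent modulo rank one if they have the same spectrum and no eigenvalues at the endpoints of its gaps. That theorem does not cover isolated eigenvalues, multiplicity, common parts, or absolutely continuous spectrum, and we know of no earlier classification modulo finite rank.

We give such a classification. Let $A$ and $B$ be bounded self-adjoint operators on a separable infinite dimensional Hilbert space, with spectral resolutions $E_A$ and $E_B$. We show that \emph{$TAT^*-B$ has finite rank for some unitary operator $T$ if and only if there is an integer $N$ such that
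\begin{enumerate}
\item the absolutely continuous parts of $A$ and $B$ are unitarily equivalent;
\item the multiplicity functions of $A$ and $B$ differ by at most $N$;
\item the ranks of $E_A(I)$ and $E_B(I)$ differ by at most $N$ for every open interval $I$.
\end{enumerate}}
\noindent Here two infinite values are regarded as equal. The same statement holds for unitary operators, and for resolvents of unbounded self-adjoint operators.

The classification follows from a more precise result. Write $\rk(U,V)$ for the least rank of $TUT^*-V$ as $T$ runs through the unitary operators. In Section 4 we associate with unitary operators $U$ and $V$ a number $\rho(U,V)$, defined in terms of their multiplicity functions, their isolated eigenvalues, and the conjugate functions of their singular spectral measures. Theorem \ref{thm:main} states that
\[
\rho(U,V)\le\rk(U,V)\le\rho(U,V)+3.
\]
In Section 7 we see that both bounds are attained for every positive integer value of $\rho$. We do not decide which of the four possible values is taken by a given pair. In particular, we do not obtain an exact criterion for rank one.

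Our argument uses the exponential representation of Aronszajn and Donoghue \cite{AD}. The idea of producing spectral measures by successive small changes of the exponent comes from \cite{P1,P2}. We change several exponents simultaneously, and we control their singular measures by means of an entropy formula proved in Section 3. For background on finite rank perturbations we refer to \cite{CMR} and to the survey \cite{FL}.

\section{The Exponential Representation}

It is convenient to replace the half-plane by the unit disk $\mathbb D$ as the domain of our functions. From now on, $\mathcal H$ is the set of analytic functions on $\mathbb D$ with nonnegative imaginary part. Normalized Lebesgue measure on $\T=\partial\mathbb D$ is denoted by $m$. The words left, right, and increasing refer to the parameter $t$ in $e^{it}$. Measures are finite, and they are positive unless the notation indicates otherwise. We set
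\[
F_\mu(z)=i\int_\T\frac{\zeta+z}{\zeta-z}\,d\mu(\zeta).
\]
Each $f\in\mathcal H$ equals $\Re f(0)+F_\mu$ for a unique $\mu$, called the measure of $f$, and $\|\mu\|=\Im f(0)$. Off the support of $\mu$ we have
\begin{equation}\label{eq:cot}
F_\mu(e^{it})=\int\cot\frac{s-t}{2}\,d\mu(e^{is}),\qquad
\frac{d}{dt}F_\mu(e^{it})=\int\frac{2\,d\mu(\zeta)}{|\zeta-e^{it}|^2}.
\end{equation}

The set $\X=\{\xi\in L^\infty(m):0\le\xi\le1\}$ is compact and metrizable in the weak* topology, which is the only topology we use on it. The functions
\[
f_\xi=\exp(\pi F_{\xi m}),\quad\xi\in\X,
\]
are exactly the elements $f$ of $\mathcal H$ with $|f(0)|=1$, and $\pi\xi$ is the boundary value of $\arg f_\xi$. When $\xi$ is the indicator of an open set, $f_\xi$ is a Kre\u\i n product in the sense of \cite{BT}. Note that $f_{1-\xi}=-1/f_\xi$. We denote by $\mu_\xi$ the measure of $f_\xi$, and we set $\nu_\xi=\mu_{1-\xi}$. One should think of $\mu_\xi$ and $\nu_\xi$ as the poles and the zeros of $f_\xi$.

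A \emph{step function} on an open subset of $\T$ is a right continuous function which is locally constant off a set with no accumulation points in that subset. Its jump at a point is the right limit minus the left limit. The next two propositions are well known, and we only indicate the proofs.

\begin{prop}\label{prop:basic}
Let $\xi\in\X$.
\begin{enumerate}
\item The measures $\mu_\xi$ and $\nu_\xi$ have the same mass, and they depend weak* continuously on $\xi$.
\item The absolutely continuous parts of $\mu_\xi$ and $\nu_\xi$ are equivalent, and their singular parts are mutually singular.
\item If $\xi'\in\X$ equals $\xi$ on an open set $W$, then $\mu_{\xi'}=e^w\mu_\xi$ and $\nu_{\xi'}=e^{-w}\nu_\xi$ on $W$, where $w=\pi F_{(\xi'-\xi)m}$ is real and continuous on $W$. As such functions $\xi'$ tend to $\xi$, $w$ tends to zero uniformly on compact subsets of $W$.
\item If $\xi$ is identically $0$ or identically $1$ on an open arc, then $\mu_\xi$ and $\nu_\xi$ vanish on that arc. In the first case $\mu_\xi$ has no atom at the left endpoint, and in the second case it has no atom at the right endpoint.
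\item The restriction of $\mu_\xi$ to an open arc $J$ is carried by a set without accumulation points in $J$ if and only if $\xi|J$ is a step function with values in $\{0,1\}$. In this case, the atoms of $\mu_\xi$ and of $\nu_\xi$ in $J$ are the points where $\xi$ jumps up and down, respectively.
\end{enumerate}
\end{prop}

\begin{proof}
Both masses equal $\sin(\pi\int\xi\,dm)$, and $f_\xi(z)$ is continuous in $\xi$ for each $z$. This gives (1). Part (2) holds because $\Im(-1/f)=\Im f/|f|^2$, and $f$ tends radially to infinity almost everywhere relative to the singular part of its measure. In (3), the function $w$ is analytic across $W$ and real on $W$, and $f_{\xi'}=e^wf_\xi$. Since $(1-s)\int|f_\xi(s\zeta)|\,dm(\zeta)\to0$ as $s\uparrow1$, the assertion follows by taking weak* limits of imaginary parts. In (4), $f_\xi$ is analytic across the arc, and it is positive there in the first case and negative in the second. By (\ref{eq:cot}), an atom at the left or right endpoint forces the limit $-\infty$ or $+\infty$, respectively. Finally, both conditions in (5) mean that $f_\xi$ is real and meromorphic on $J$. Its sign then changes from $+$ to $-$ at the poles and from $-$ to $+$ at the zeros.
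\end{proof}

We write $Z_\mu$ for multiplication by the variable on $L^2(\mu)$, and $\cong$ for unitary equivalence.

\begin{prop}\label{prop:rank-one}
Two unitary operators satisfy $\rk(U,V)\le1$ if and only if $U\cong S\oplus Z_{\mu_\xi}$ and $V\cong S\oplus Z_{\nu_\xi}$ for some $\xi\in\X$ and some unitary operator $S$. Either summand may be absent. The perturbation can be chosen to have norm $|\exp(2\pi i\int\xi\,dm)-1|$.
\end{prop}

\begin{proof}
A unitary rank one perturbation of $U$ has the form $U_\alpha=U(I+(\alpha-1)P)$, where $\alpha=e^{2\pi ia}$, $0<a<1$, and $P$ is the projection onto the span of a unit vector. This vector generates the same reducing subspace for $U$ and $U_\alpha$, and the two operators agree on the orthogonal complement. Its spectral measures $\sigma$ and $\sigma_\alpha$ are related by Clark's formulas
\[
F_\sigma=i\,\frac{1+b}{1-b},\qquad F_{\sigma_\alpha}=i\,\frac{\alpha+b}{\alpha-b},
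\]
where $b$ is an analytic self-map of $\mathbb D$; see \cite{Clark} and \cite[Section 2]{P1}. The function $F_\sigma+\cot\pi a$ is a positive multiple of some $f_\xi$ with $\int\xi\,dm=a$, and these formulas show that $\mu_\xi$ and $\nu_\xi$ are positive multiples of $\sigma$ and $\sigma_\alpha$. Every $\xi$ other than the constants $0$ and $1$ arises in this way. The two constants correspond to the zero perturbation.
\end{proof}

\section{An Entropy Formula}

If $\sigma$ is a nonzero singular measure, then $F_\sigma$ has real, nonzero boundary values almost everywhere. We denote by $\theta_\sigma$ the indicator of the set $\{\zeta\in\T:F_\sigma(\zeta)<0\}$. For a probability measure $\sigma$ we have $F_\sigma=f_{\theta_\sigma}$, and we set
\[
H(\sigma|\mu)=\int\log\frac{d\sigma}{d\mu}\,d\sigma
\]
if $\sigma\ll\mu$, and $H(\sigma|\mu)=+\infty$ otherwise. This relative entropy is weak* lower semicontinuous in the pair $(\sigma,\mu)$, being the supremum of $\int u\,d\sigma-\int e^{u-1}\,d\mu$ over all real continuous functions $u$.

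\begin{thm}\label{thm:entropy}
For every singular probability measure $\sigma$ on $\T$ and every $\xi\in\X$,
\begin{equation}\label{eq:entropy}
H(\sigma|\mu_\xi)=\pi\int_\T|\xi-\theta_\sigma|\,|F_\sigma|\,dm.
\end{equation}
\end{thm}

\begin{proof}
Write $F=F_\sigma$, $f=f_\xi$, and $\theta=\theta_\sigma$. To prove the inequality $\ge$, we may assume that $H(\sigma|\mu_\xi)$ is finite. Then $\alpha=\arg F$ and $\beta=\arg f$ take values in $(0,\pi)$ on $\mathbb D$, and
\[
\Im\Big(F\log\frac Ff\Big)=\Im F\,\log\frac{\Im F}{\Im f}-|F|\,Q,\qquad
Q=\sin\alpha\,\log\frac{\sin\alpha}{\sin\beta}+(\beta-\alpha)\cos\alpha.
\]
The left side is harmonic and it vanishes at the origin. Hence the two terms on the right have the same mean on each circle $|z|=s<1$. By Jensen's inequality, the first term is at most the Poisson integral of $\log(d\sigma/d\mu_\xi)\,d\sigma$, so its mean is at most $H(\sigma|\mu_\xi)$. We have $Q\ge0$ because $\log\sin$ is concave. Moreover, $Q\ge\sin\alpha\log\sin\alpha+(\beta-\alpha)\cos\alpha$, and this last function has radial limit $\pi|\xi-\theta|$ almost everywhere. Fatou's lemma yields the desired inequality.

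For the opposite inequality, consider first the case in which $\xi=\theta$ near the support of $\sigma$. By Proposition \ref{prop:basic}(3), $\mu_\xi=e^w\sigma$ near this support, where $w=\pi F_{(\xi-\theta)m}$. The cotangent kernel is antisymmetric, so Fubini's theorem gives
\[
H(\sigma|\mu_\xi)=-\int w\,d\sigma=\pi\int(\xi-\theta)F\,dm.
\]
This is (\ref{eq:entropy}) because $(\xi-\theta)F\ge0$.

In general, choose compact Lebesgue null sets $C_l$ with $\sigma(C_l)\to1$, and let $\sigma_l$ be the normalized restriction of $\sigma$ to $C_l$. Kolmogorov's weak type inequality shows that $F_{\sigma_l}\to F$ in measure. Thus there are sets $E_l$, at positive distance from $C_l$, such that $m(E_l)\to1$ and $\sup_{E_l}|F_{\sigma_l}/F-1|\to0$. In particular, $\theta_{\sigma_l}=\theta$ on $E_l$ for large $l$. Let $\xi_l$ equal $\xi$ on $E_l$ and $\theta_{\sigma_l}$ elsewhere. Then $\xi_l\to\xi$, and the special case applies to $\sigma_l$ and $\xi_l$. By semicontinuity,
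\[
H(\sigma|\mu_\xi)\le\liminf_{l\to\infty}\pi\int_{E_l}|\xi-\theta|\,|F_{\sigma_l}|\,dm\le\pi\int|\xi-\theta|\,|F|\,dm.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:entropy}
Let $\sigma$ be a nonzero singular measure, and let $\xi\in\X$. If $(\xi-\theta_\sigma)F_\sigma$ is integrable, then $\sigma\ll\mu_\xi$. If $\sigma$ is bounded by a constant multiple of $\mu_\xi$, then $(\xi-\theta_\sigma)F_\sigma$ is integrable.
\end{cor}

For a point mass $\sigma$, this is the criterion of Martin and Putinar for atoms of $\mu_\xi$; see \cite[Lemma 3.8]{P1}. A pointwise comparison of singular parts by means of principal value integrals is found in \cite[Lemma 3.7]{P1}.

\section{Shift Functions}

Fix unitary operators $U$ and $V$ on separable infinite dimensional spaces. We denote by $[U]$ the multiplicity function of $U$, with values in $\{0,1,\dots,\infty\}$. It is defined almost everywhere relative to any measure $\omega$ with respect to which the spectral measure of $U$ is absolutely continuous, and it determines $U$ up to unitary equivalence. At a single point, $[U](t)$ means $\dim\ker(U-t)$. We abbreviate $[Z_\mu]$ to $[\mu]$; this is the indicator of $\{d\mu/d\omega>0\}$. A relation among several multiplicity functions \emph{holds on a Borel set} $E$ if it holds $\omega$-almost everywhere on $E$, with one $\omega$ serving for all of them. Our relations are true when all the functions vanish, so the choice of $\omega$ does not matter. The relation holds $\tau$-almost everywhere if it holds on a Borel set which carries $\tau$.

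A \emph{system} of length $r$ is an element $\Phi=(\xi_1,\dots,\xi_r)$ of $\X^r$. Given a system, we write $\mu_j=\mu_{\xi_j}$, $\nu_j=\nu_{\xi_j}$, and
\[
M_0=[U],\qquad M_j=M_{j-1}-[\mu_j]+[\nu_j],\quad1\le j\le r.
\]
We say that $\Phi$ is \emph{exact} on $E$ if the relations
\[
[\mu_j]\le M_{j-1},\quad1\le j\le r,\qquad M_r=[V]
\]
hold on $E$. Informally, the product $f_{\xi_1}\cdots f_{\xi_r}$ has the poles and zeros dictated by $U$ and $V$, and each pole of a factor is supplied either by $U$ or by a zero of an earlier factor. By Proposition \ref{prop:basic}(3), exactness on $E$ depends only on the values of $\Phi$ in a neighborhood of $E$.

\begin{lem}\label{lem:exact}
We have $\rk(U,V)\le r$ if and only if some system of length $r$ is exact on $\T$.
\end{lem}

\begin{proof}
If $\rank(U-V)\le r$, diagonalization expresses $U^*V$ as a product of $r$ unitary operators, each of which differs from the identity by rank at most one. Thus $\rk(U,V)\le r$ if and only if there is a chain $U=U_0,\dots,U_r\cong V$ with $\rk(U_{j-1},U_j)\le1$. By Proposition \ref{prop:rank-one}, such chains correspond to exact systems with $M_j=[U_j]$.
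\end{proof}

If $\rk(U,V)$ is finite, then $U$ and $V$ have equivalent absolutely continuous parts and the same essential spectrum $K\ne\varnothing$. We set $\rho(U,V)=\infty$ when one of these two conditions fails, and we assume for now that both hold. The components of $\Omega=\T\setminus K$ are called \emph{gaps}. Let $\lambda$ be the singular part of a scalar spectral measure of $U\oplus V$, and put $d=[U]-[V]$, with $d=0$ where both terms are infinite.

A \emph{shift function of height} $n$ is a step function $\eta:\Omega\to\{0,1,\dots,n\}$ for which the following conditions hold.
\begin{enumerate}
\item[(a)] The jump of $\eta$ at each $t\in\Omega$ equals $d(t)$.
\item[(b)] We have $|d|\le n$ almost everywhere relative to $\lambda$.
\item[(c)] For each integer $k\ne0$, the restriction of $\lambda$ to $K\cap\{d=k\}$ is equivalent to a measure $\sigma_k$ such that
\begin{equation}\label{eq:shift}
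\int_{\{\eta<|k|\}}(kF_{\sigma_k})^-\,dm+\int_{\{\eta>n-|k|\}}(kF_{\sigma_k})^+\,dm<\infty.
\end{equation}
\end{enumerate}
Here $x^\pm=\max\{\pm x,0\}$. We define $\rho(U,V)$ to be the least height of a shift function, or $\infty$ if there is none. On each gap, $\eta$ is just the difference of the two eigenvalue counting functions, up to an additive constant. If $K=\T$, then $\rho(U,V)$ is the essential supremum of $|d|$.

There is a symmetry which we use several times. Interchange $U$ and $V$, replace $\eta$ by $n-\eta$, and replace $(\xi_1,\dots,\xi_r)$ by $(1-\xi_r,\dots,1-\xi_1)$. This \emph{reversal} preserves shift functions and exactness. It changes the sign of $d$, and it interchanges $\mu_j$ and $\nu_{r+1-j}$.

\begin{prop}\label{prop:necessity}
If $(\xi_1,\dots,\xi_n)$ is exact on $\T$, then the restriction $\eta$ of $\xi_1+\dots+\xi_n$ to $\Omega$ is a shift function of height $n$. Consequently, $\rho(U,V)\le\rk(U,V)$.
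\end{prop}

\begin{proof}
The operator $Z_{\mu_j}$ is a direct summand of $U_{j-1}$, whose essential spectrum is $K$. By Proposition \ref{prop:basic}(5), $\xi_j|\Omega$ is a step function with values in $\{0,1\}$ and jumps $[\mu_j]-[\nu_j]$. Conditions (a) and (b) follow.

By reversal, it is enough to prove (c) for $k>0$. Almost everywhere on $\{d=k\}$, at least $k$ of the functions $[\mu_j]$ equal $1$. Hence the restriction of $\lambda$ to $K\cap\{d=k\}$ is a countable sum of nonzero measures $\tau$ with the following property: there is a set $P$ of $k$ indices such that $\tau$ is bounded by a multiple of $\mu_j$ for every $j\in P$. At a point where $\eta<k$, some $\xi_j$ with $j\in P$ equals $0$. At a point where $\eta>n-k$, some $\xi_j$ with $j\in P$ equals $1$. The left side of (\ref{eq:shift}), with $\tau$ in place of $\sigma_k$, is therefore at most
\[
k\sum_{j\in P}\int|\xi_j-\theta_\tau|\,|F_\tau|\,dm,
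\]
and this is finite by Corollary \ref{cor:entropy}. That left side is homogeneous and subadditive as a function of the measure. It is countably subadditive by the weak type inequality and Fatou's lemma. We obtain $\sigma_k$ by adding the measures $\tau$ with sufficiently small positive weights.
\end{proof}

\section{Admissible Systems}

Throughout this section $\eta$ is a fixed shift function of height $n$, and $\sigma_k$ are the measures in (c). We consider systems of length $r=n+1+2h$, where $h\in\{0,1\}$. Such a system is \emph{admissible} if, on every gap $J$,
\begin{enumerate}
\item[(i)] each $\xi_j$ is a step function with values in $\{0,1\}$;
\item[(ii)] $\xi_1+\dots+\xi_r=\eta+c_J$ for some constant $c_J\in\{h,h+1\}$;
\item[(iii)] the jump of each partial sum $\xi_1+\dots+\xi_j$ at $t\in J$ is at most $[U](t)$.
\end{enumerate}
Nothing is required on $K$. Given (i) and (ii), condition (iii) says that $M_j\ge0$ on $\Omega$, and it is equivalent to exactness on $\Omega$ by Proposition \ref{prop:basic}(5). Reversal preserves admissibility, since it replaces $c_J$ by $2h+1-c_J$.

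Our first lemma provides admissible systems in which some components produce the poles required by $\sigma_k$, while one further component is constant. The case $k=0$ shows in particular that admissible systems exist.

\begin{lem}\label{lem:models}
Let $0\le k\le n$. There exist $\varphi_1,\dots,\varphi_k\in\X$ with the following properties.
\begin{enumerate}
\item $\sigma_k\ll\mu_{\varphi_j}$ for $1\le j\le k$.
\item $0\le\eta-(\varphi_1+\dots+\varphi_k)\le n-k$ on $\Omega$.
\item For $k<q\le r$ and $\kappa\in\{0,1\}$, there is an admissible system which begins with $\varphi_1,\dots,\varphi_k$ and whose $q$th component is identically $\kappa$. If $h=1$, its constants $c_J\in\{1,2\}$ can be prescribed arbitrarily.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta=\theta_{\sigma_k}$, or $\theta=0$ if $k=0$ or $\sigma_k=0$. By (\ref{eq:cot}), $\theta$ is nonincreasing on each gap. For $j\le k$ set $\varphi_j=\theta$ on $K$. On $\Omega$, let $\varphi_j$ be the indicator of $\{\eta\ge j\}$ where $\theta=1$, and the indicator of $\{\eta>n-j\}$ where $\theta=0$. Then $\varphi_j$ differs from $\theta$ only on
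\[
\{\theta=1,\ \eta<k\}\cup\{\theta=0,\ \eta>n-k\},
\]
so (1) follows from (\ref{eq:shift}) and Corollary \ref{cor:entropy}. On $\Omega$, the sum $p_j=\varphi_1+\dots+\varphi_j$ equals $\min\{\eta,j\}$ where $\theta=1$, and $(\eta-n+j)^+$ where $\theta=0$. This gives (2). These expressions are nondecreasing in $\theta$ and in $\eta$, with Lipschitz constant $1$ in $\eta$. Therefore the jumps of $p_j$ are at most $d^+\le[U]$.

To prove (3), take $c_J=\kappa$ if $h=0$, and take the prescribed constants if $h=1$. In both cases $0\le c_J-\kappa\le2h$, so the function $g=\eta+c_J-\kappa-p_k$ takes values in $\{0,\dots,r-k-1\}$. Fill the $r-k-1$ remaining positions, in order, with the indicators of the subsets $\{g\ge1\},\dots,\{g\ge r-k-1\}$ of $\Omega$. Conditions (i) and (ii) are clear. A partial sum with more than $k$ terms differs by a constant from $p_k+\min\{g,l\}$ for some $l$. Its jumps lie between those of $p_k$ and those of $\eta$, and thus (iii) holds.
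\end{proof}

We next show how to pass from one admissible system to another. A point $x\in K$ has a left side and a right side. A side is \emph{essential} if $K$ accumulates at $x$ from that side. Otherwise the side lies in a gap. It is then called \emph{discrete} if eigenvalues of $U\oplus V$ accumulate at $x$ from that side, and \emph{free} if they do not. On a free side, every admissible system is constant near $x$, because its partial sums are bounded, integer valued, and nonincreasing there. If both sides of $x$ are free, then $[U](x)=[V](x)=\infty$, and every system is exact at $x$.

\begin{lem}\label{lem:patch}
Let $\Phi$ and $\Psi$ be admissible systems of the same length, and let $x\in K$. Each of the following changes can be made so that $\Phi$ remains admissible.
\begin{enumerate}
\item On a finite union of open arcs with endpoints in $K$, we can replace $\Phi$ by $\Psi$.
\item Suppose that a discrete side of $x$ lies in a gap $J$ on which $\Phi$ and $\Psi$ have the same constant $c_J$. By a change on an arbitrarily short subarc of $J$ ending at $x$, we can make $\Phi$ equal to $\Psi$ near $x$ on that side. If the first $k$ components of $\Phi$ and $\Psi$ agree on this subarc, they are not changed.
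\item Suppose that the right (respectively, left) side of $x$ is free. On every sufficiently short arc on that side, we can rearrange the constant values of the components of $\Phi$ so that the ones come first (respectively, last).
\end{enumerate}
\end{lem}

\begin{proof}
In (1), each gap is either contained in the union or disjoint from it. In (3), one new discontinuity is created in the gap, and no partial sum increases at that point.

For (2), let $a$ be a step function on $J$ with jumps $[U]$, and set $a_j=a-\xi_1-\dots-\xi_j$ for $0\le j\le r$. Admissibility on $J$ means that the step functions $a_j$ are nondecreasing, $a_{j-1}-a_j\in\{0,1\}$, $a_0=a$, and $a_r=a-\eta-c_J$. Define $a_j'$ in the same way from $\Psi$. Suppose that we are on the left side of $x$, choose $u\in J$ close to $x$, and replace $a_j(t)$ for $t$ between $u$ and $x$ by
\[
\max\{a_j(u),a_j'(t)\}.
\]
All the conditions just listed are preserved, and $a_j$ is unchanged if it agrees with $a'_j$ on this arc. Since the side is discrete and $\eta$ is bounded, every $a'_j$ tends to $+\infty$ at $x$. Thus the new functions equal $a_j'$ near $x$. On the right side of $x$ we use the minimum instead of the maximum.
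\end{proof}

Call a compact set $C\subset K$ \emph{thin} if it is a single point, or if it is Lebesgue null and contains no endpoint of a gap. In the second case, every neighborhood of $C$ contains a smaller one which is a finite union of open arcs with endpoints in $K$. Since the endpoints of gaps form a countable set, inner regularity shows that any singular measure on $K$ is carried, apart from arbitrarily small mass, by finitely many disjoint thin sets on which $d$ is constant.

\begin{prop}\label{prop:local}
Let $\Phi$ be admissible, and let $\tau\ne0$ be a measure carried by a thin set $C$, such that $d$ is constant $\tau$-almost everywhere. If $h=0$, assume that no point of $C$ has a discrete side. For every neighborhood $W$ of $C$, there is an admissible system which equals $\Phi$ outside $W$ and is exact $\tau$-almost everywhere.
\end{prop}

\begin{proof}
By reversal we may assume that the constant value $k$ of $d$ is nonnegative. If $k>0$, then $\tau\ll\sigma_k$. Let $\varphi_1,\dots,\varphi_k$ be given by Lemma \ref{lem:models}. There is nothing to do if $C$ is a point with two free sides.

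Suppose that $C=\{x\}$ and exactly one side of $x$ is free. We begin by applying Lemma \ref{lem:patch}(3) inside $W$. After this, the first $k$ components agree with $\varphi_1,\dots,\varphi_k$ near $x$ on the free side. Indeed, each $\varphi_j$ is constant there, and $\mu_{\varphi_j}$ has an atom at $x$. If the free side is the right one, Proposition \ref{prop:basic}(4) gives $\varphi_j=1$. Then $\eta\ge k$ by Lemma \ref{lem:models}(2), so $\Phi$ has at least $k$ ones. If it is the left one, then $\varphi_j=0$ and $\eta\le n-k$, so $\Phi$ has at least $k$ zeros. For $q>k$, denote by $\kappa_q$ the value of the $q$th component near $x$ on the free side. This side will not be changed again. If there is no free side, set $\kappa_q=0$.

Let $\Psi_q$ be the system given by Lemma \ref{lem:models}(3) for $q$ and $\kappa_q$, chosen to have the same constant as $\Phi$ on any gap containing a discrete side of a point of $C$. Take a sequence $q_1,q_2,\dots$ in which each of the numbers $k+1,\dots,r$ occurs infinitely often. Starting with $\Phi^0=\Phi$ and $W_1=W$, we construct admissible systems $\Phi^l$ and decreasing neighborhoods $W_l$ of $C$ as follows. Using parts (1) and (2) of Lemma \ref{lem:patch} with $\Psi_{q_l}$, change $\Phi^{l-1}$ inside $W_l$ to a system $\Phi^l$ whose first $k$ components equal $\varphi_1,\dots,\varphi_k$ near $C$, and whose component with index $q_l$ equals $\kappa_{q_l}$ near $C$. The two measures of this last component vanish on $C$. The function $\xi\mapsto\mu_\xi(C)+\nu_\xi(C)$ is upper semicontinuous, and $m(C)=0$. Therefore we can choose $W_{l+1}\subset W_l$ so small that
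\[
\mu_\xi(C)+\nu_\xi(C)<1/l
\]
for every $\xi\in\X$ which agrees with that component outside $W_{l+1}$. We also require that $W_{l+1}$ lie within distance $1/l$ of $C$, and that the first $k$ components of $\Phi^l$ equal $\varphi_1,\dots,\varphi_k$ on $W_{l+1}$. These $k$ components are then not changed after the first step.

Each compact subset of $\T\setminus C$ is affected only finitely many times. Hence the systems $\Phi^l$ converge off $C$ to an admissible system, which equals $\Phi^l$ outside $W_{l+1}$. For this system we have $\mu_q(C)=\nu_q(C)=0$ when $q>k$. When $j\le k$ we have $\tau\ll\mu_j$, and therefore $\tau\perp\nu_j$, by Proposition \ref{prop:basic}(3) and (2). Since $[U]=[V]+k$ almost everywhere relative to $\tau$, the system is exact $\tau$-almost everywhere.
\end{proof}

\section{Equivalence Modulo Finite Rank}

Proposition \ref{prop:local} installs the zeros and poles that we want, but it may create unwanted ones nearby. The following lemma supplies a place to which an unwanted pole can be moved. We keep the shift function $\eta$ of height $n$.

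\begin{lem}\label{lem:move}
Let $I$ be an open arc which meets $K$ and has distinct endpoints in $K$, and let $1\le j\le n+3$. There is an admissible system of length $n+3$ whose $j$th component $\vartheta$ has the following properties.
\begin{enumerate}
\item On $I$, we have $\vartheta=0$ near the left endpoint and $\vartheta=1$ near the right endpoint.
\item The system is exact $\mu_\vartheta$-almost everywhere.
\end{enumerate}
\end{lem}

\begin{proof}
We first choose a measure $\tau\ne0$ with compact support in $I$. If $j\ge2$, let $\tau$ be a point mass, placed in $I\cap\Omega$ unless $I\subset K$. If $j=1$ and $U$ has an eigenvalue in $I\cap\Omega$, let $\tau$ be a point mass at that eigenvalue. In the remaining case, $\eta$ is nonincreasing on each gap contained in $I$, and thus no point of $I\cap K$ has a discrete side. The spectral measure of $U$ charges $I$, and hence it charges $I\cap K$. We take $\tau$ on $I\cap K$ to be absolutely continuous relative to this spectral measure, and either absolutely continuous relative to $m$ or carried by a thin set on which $d$ is constant.

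In every case, some admissible system $\Theta$ of length $n+1$ is exact $\tau$-almost everywhere. If $\tau$ is carried by $\Omega$, any admissible system will do. The same is true if $\tau\ll m$, for then $[\mu_l]=[\nu_l]\le1\le[U]=[V]$ almost everywhere relative to $\tau$. Otherwise we apply Proposition \ref{prop:local} with $h=0$.

Let $v$ be the right endpoint of $I$, and define $\vartheta\in\X$ by requiring that $f_\vartheta$ be a positive multiple of $F_\tau-F_\tau(v)$. Then $\mu_\vartheta$ is a positive multiple of $\tau$, and (1) follows from (\ref{eq:cot}).

If $j=1$, place the pair $(\vartheta,1-\vartheta)$ in front of $\Theta$. The resulting system is admissible, because an upward jump of $\vartheta$ in $\Omega$ can only occur at an eigenvalue of $U$. It satisfies (2) because $[\tau]\le[U]$ and $M_2=M_0$. If $j\ge2$, insert the pair $(1-\vartheta,\vartheta)$ after the first $j-2$ components of $\Theta$. The only downward jump of $\vartheta$ is now at $v\in K$, so the system is again admissible. At the atom of $\tau$, the inserted pair raises the multiplicity by one and then lowers it by one. This proves (2).
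\end{proof}

\begin{prop}\label{prop:extend}
Let $\Phi$ be an admissible system of length $n+3$ which is exact on a compact set $C$, and let $\varepsilon>0$. There exist an admissible system $\Phi'$, arbitrarily close to $\Phi$, and a compact set $C'\supset C$ with the following properties. We denote by $\mu'_j,\nu'_j$ the measures of $\Phi'$.
\begin{enumerate}
\item $\Phi'$ is exact on $C'$.
\item $\Phi'=\Phi$ near $C$, and on $C$ we have $\mu_j'\ge(1-\varepsilon)\mu_j$ and $\nu'_j\ge(1-\varepsilon)\nu_j$ for all $j$.
\item One of the measures $\lambda,\mu'_1,\nu'_1,\dots,\mu'_{n+3},\nu'_{n+3}$, whose place in this list is specified in advance, assigns mass less than $\varepsilon$ to $\T\setminus C'$.
\end{enumerate}
\end{prop}

\begin{proof}
All changes will be made outside a fixed neighborhood of $C$. Exactness on $C$ is then preserved, and (2) follows from Proposition \ref{prop:basic}(3) as soon as $\Phi'$ is close enough to $\Phi$. By inner regularity, it suffices to make $\Phi'$ exact outside a Borel set to which the specified measure assigns mass less than $\varepsilon$.

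Suppose that this measure is $\lambda$. Apart from mass less than $\varepsilon$, its restriction to $\T\setminus C$ is carried by $\Omega$ and by finitely many disjoint thin subsets of $K\setminus C$ on which $d$ is constant. We apply Proposition \ref{prop:local} in small disjoint neighborhoods of these sets, and we are done.

By reversal, it remains to treat the measure $\mu'_j$ for a given $j$. Choose a finite union $W\supset C$ of open arcs such that $\mu_j(\overline W\setminus C)<\varepsilon$. Among systems equal to $\Phi$ on $W$, the number $\mu'_j(\overline W)$ is upper semicontinuous and $\mu'_j(C)$ is continuous. Thus $\mu'_j(\overline W\setminus C)<\varepsilon$ when $\Phi'$ is close to $\Phi$. We show in two steps that such a system $\Phi'$ can be made exact $\mu'_j$-almost everywhere outside $\overline W$.

The first step reduces the unwanted part of $\mu_j$ to finitely many atoms. Indicators of finite unions of arcs are dense in $\X$, so we may choose one of them, say $s$, close to $\xi_j$. Let $G$ be a finite union of gaps such that $m(\Omega\setminus G)$ is small, and such that $G$ includes every gap containing a jump of $s$ or a boundary point of $W$. Replace $\xi_j$ by $s$ on $K\setminus W$. On each gap disjoint from $G\cup W$, the function $s$ is constant. On such a gap, replace all of $\Phi$ by an admissible system whose $j$th component is this constant, as provided by Lemma \ref{lem:models} with $k=0$. The new system is admissible, it is as close to $\Phi$ as we please, and its $j$th component equals $s$ outside $G\cup W$. Let $X$ be the finite set of points in $K\setminus\overline W$ which are jumps of $s$ or endpoints of gaps in $G$. By Proposition \ref{prop:basic}(4), the new measure $\mu_j$ is carried by $\overline W\cup\Omega\cup X$.

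The second step deals with the points $x\in X$. The changes are made on short arcs whose closures are pairwise disjoint, avoid $\overline W$, and contain no other point of $X$. If both sides of $x$ are free, the system is already exact at $x$. Otherwise, suppose that the right side of $x$ is not free. We arrange that $\xi_j=0$ immediately to the right of $x$, and this removes any atom of $\mu_j$ at $x$ by Proposition \ref{prop:basic}(4). If the side is discrete, we use Lemma \ref{lem:patch}(2) and Lemma \ref{lem:models} with $k=\kappa=0$ and $q=j$; the change takes place within a gap. If the side is essential, then $\xi_j$ is constant on some arc to the right of $x$, and we need only consider the case in which this constant is $1$. Choose $v\in K$ inside that arc and close to $x$. On the arc $I$ from $x$ to $v$, substitute the system given by Lemma \ref{lem:move}. Then $\xi_j=0$ just to the right of $x$, $\xi_j=1$ in a neighborhood of $v$, and the system is exact $\mu_j$-almost everywhere on $I$. If the right side of $x$ is free and the left side is not, the same two constructions produce $\xi_j=1$ immediately to the left of $x$.

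Let $\Phi'$ be the resulting admissible system. Outside $\overline W$, the measure $\mu'_j$ is carried by $\Omega$, by points with two free sides, and by the arcs $I$. On each of these sets $\Phi'$ is exact $\mu_j'$-almost everywhere.
\end{proof}

We can now prove our main result.

\begin{thm}\label{thm:main}
Any two unitary operators $U$ and $V$ on separable infinite dimensional Hilbert spaces satisfy
\[
\rho(U,V)\le\rk(U,V)\le\rho(U,V)+3.
\]
\end{thm}

\begin{proof}
The first inequality is Proposition \ref{prop:necessity}. For the second, fix a shift function of height $n$, an admissible system $\Phi^0$ of length $n+3$, and $C_0=\varnothing$. Obtain $\Phi^l$ and $C_l$ from $\Phi^{l-1}$ and $C_{l-1}$ by Proposition \ref{prop:extend} with $\varepsilon=2^{-l}$. We specify each place in the list of measures infinitely often, and we take the successive systems so close to each other that they converge to some $\Phi\in\X^{n+3}$. We claim that $\Phi$ is exact on $\T$.

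Denote by $\mu_j^l$ and $\mu_j$ the measures associated with $\Phi^l$ and $\Phi$. For $l'>l$ we have $\mu_j^{l'}\ge(1-2^{-l})\mu_j^l|C_l$, and therefore
\begin{equation}\label{eq:lower}
\mu_j\ge(1-2^{-l})\,\mu_j^l|C_l.
\end{equation}
Also, $\|\mu^l_j\|\to\|\mu_j\|$, and $\mu_j^l(\T\setminus C_l)<2^{-l}$ for infinitely many $l$. Along these values of $l$, the difference of the two sides of (\ref{eq:lower}) has mass tending to zero, so $\mu_j^l|C_l$ converges to $\mu_j$ in norm. It follows that $\mu_j$ is carried by $E=\bigcup_lC_l$. Moreover, the measures $\mu_j^{l'}$ with $l'\ge l$ are all equivalent on $C_l$. Norm convergence and (\ref{eq:lower}) now show that $\mu_j$ is equivalent to $\mu_j^l$ on $C_l$ for $l\ge1$. The same conclusions hold for $\nu_j$. Hence $\Phi$ is exact on each $C_l$, and thus on $E$.

The measures $\mu_j$, $\nu_j$, and $\lambda$ all vanish on $\T\setminus E$. On this set $M_j=[U]=[V]$, because the absolutely continuous parts of $U$ and $V$ are equivalent. This proves the claim, and Lemma \ref{lem:exact} gives $\rk(U,V)\le n+3$.
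\end{proof}

Condition (\ref{eq:shift}) becomes vacuous when the height is large enough, and this leads to the classification.

\begin{thm}\label{thm:classification}
For unitary operators $U$ and $V$ on a separable infinite dimensional Hilbert space, the following are equivalent.
\begin{enumerate}
\item There is a unitary operator $T$ such that $TUT^*-V$ has finite rank.
\item There is an integer $N\ge0$ such that
\begin{enumerate}
\item the absolutely continuous parts of $U$ and $V$ are unitarily equivalent;
\item $[U]\le[V]+N$ and $[V]\le[U]+N$ on $\T$;
\item $\rank E_U(I)\le\rank E_V(I)+N$ and $\rank E_V(I)\le\rank E_U(I)+N$ for every open arc $I$.
\end{enumerate}
\end{enumerate}
If $N$ is the least such integer, then $N\le\rk(U,V)\le3N+3$.
\end{thm}

\begin{proof}
If $\rk(U,V)=n$ is finite, there is a shift function of height $n$, and (2) holds with $N=n$. Indeed, the two ranks in (2c) are infinite when $I$ meets $K$, while on compact subarcs of a gap their difference is an increment of the shift function.

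Conversely, assume (2). By (2c) the essential spectra coincide, and the difference of the eigenvalue counting functions has oscillation at most $N$ on each gap. After adding a suitable integer on each gap, we obtain a step function $\eta$ with jumps $d$ such that $N\le\eta\le2N$. This is a shift function of height $3N$, since the sets of integration in (\ref{eq:shift}) are empty for $|k|\le N$, and $\sigma_k=0$ for $|k|>N$. Theorem \ref{thm:main} concludes the proof.
\end{proof}

\begin{cor}
Let $A$ and $B$ be self-adjoint operators, not necessarily bounded, on a separable infinite dimensional Hilbert space. There is a unitary operator $T$ such that $T(A+i)^{-1}T^*-(B+i)^{-1}$ has finite rank if and only if conditions \emph{(1)--(3)} of the introduction hold for some $N$. For bounded $A$ and $B$, this rank equals the rank of $TAT^*-B$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:classification} to the Cayley transforms $I-2i(A+i)^{-1}$ and $I-2i(B+i)^{-1}$. Neither has the eigenvalue $1$, and an open arc corresponds to at most two open intervals of $\mathbb R$. The last assertion follows from the resolvent identity.
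\end{proof}

As in the Weyl--von Neumann theorem, the perturbation can be made small if no isolated eigenvalue has to move.

\begin{cor}
Assume that $U$ and $V$ satisfy \emph{(2a)} and \emph{(2b)} of Theorem \ref{thm:classification}, that they have the same essential spectrum $K$, and that $[U]=[V]$ off $K$. For every $\varepsilon>0$ there is a unitary operator $T$ such that $TUT^*-V$ has rank at most $2N+3$ and norm less than $\varepsilon$.
\end{cor}

\begin{proof}
The constant $N$ is a shift function of height $2N$. In the proof of Theorem \ref{thm:main}, let $\Phi^0$ consist of $N+1$ components identically equal to $1$ and $N+2$ components identically equal to $0$. The limit $\Phi$ can be kept arbitrarily close to $\Phi^0$, so that each $\int\xi_j\,dm$ is close to $0$ or $1$. The norm formula in Proposition \ref{prop:rank-one} yields the conclusion.
\end{proof}

\section{Sharpness}

The lower bound in Theorem \ref{thm:main} is attained when $U$ is the identity and $V=I-2P$ for a projection $P$ of rank $n$. For the upper bound we use a Kre\u\i n product of the kind considered in \cite[Section 6]{BT}. Let $K$ be the ternary Cantor set constructed on a proper closed arc of $\T$, let $\theta$ be the indicator of the union of the left halves of all its gaps, and set $\sigma=\mu_\theta$. By Proposition \ref{prop:basic}(5), the support of $\sigma$ is $K$. No endpoint $x$ of a gap is an atom of $\sigma$. Indeed, infinitely many gaps have length comparable to their distance from $x$, so $(\theta-\theta_{\delta_x})F_{\delta_x}$ is not integrable, and Corollary \ref{cor:entropy} applies.

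\begin{prop}
Let $n\ge1$, and let $D$ be a diagonal operator whose eigenvalues are the midpoints of the gaps of $K$, each with multiplicity $n$. The operators $U=Z_\sigma$ and $V=Z_\sigma\oplus D$ satisfy $\rho(U,V)=n$ and $\rk(U,V)=n+3$.
\end{prop}

\begin{proof}
We have $d=0$ on $K$ and $d=-n$ at the midpoints. Thus $n\theta$ is a shift function of height $n$, and no smaller height is possible. By Theorem \ref{thm:main} and Lemma \ref{lem:exact}, it suffices to show that no system $(\xi_1,\dots,\xi_{n+2})$ is exact on $\T$.

Suppose that such a system exists. By Proposition \ref{prop:necessity}, $\sum_j\xi_j=n\theta+c$ almost everywhere, where $c$ is constant on each gap and takes values in $\{0,1,2\}$. Since $[U]=[V]=1$ almost everywhere relative to $\sigma$, we have
\begin{equation}\label{eq:balance}
\sum_j[\mu_j]=\sum_j[\nu_j]\quad\sigma\text{-almost everywhere}.
\end{equation}
The operators $U$ and $V$ are not equivalent, so there is a first index $p$ with $\mu_p\ne0$, and exactness gives $\mu_p\ll\sigma$. By (\ref{eq:balance}) and Proposition \ref{prop:basic}(2), there exist $q\ne p$ and a measure $\tau\ne0$ which is bounded by multiples of each of $\sigma$, $\mu_p$, and $\nu_q$.

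Write $g_1\equiv g_2$ if $(g_1-g_2)F_\tau$ is integrable. By Corollary \ref{cor:entropy}, $\theta\equiv\xi_p\equiv1-\xi_q\equiv\theta_\tau$. Hence
\begin{equation}\label{eq:rest}
\sum_{j\ne p,q}\xi_j\equiv n\theta+c-1.
\end{equation}
The left side lies in $[0,n]$. Let $\mathcal J$ be the collection of gaps on which $c\ne1$. Each $J\in\mathcal J$ has a half $J'$ on which the right side of (\ref{eq:rest}) equals $-1$ or $n+1$. Therefore
\begin{equation}\label{eq:halves}
\sum_{J\in\mathcal J}\int_{J'}|F_\tau|\,dm<\infty.
\end{equation}

We want to replace $J'$ by $J$ in this sum. Denote by $|J|$ the length of $J$, and by $J^*$ the set of points at distance less than $|J|$ from $J$. By (\ref{eq:cot}), there is an absolute constant $\gamma>0$ such that
\begin{equation}\label{eq:slope}
\int_{J'}|F_\tau|\,dm\ge\gamma|J|^2\inf_JF'_\tau\ge\frac\gamma2\,\tau(J^*),
\end{equation}
where $F'_\tau$ is the derivative along $\T$. Thus $\sum_{J\in\mathcal J}\tau(J^*)<\infty$. Remove from $\tau$ its mass on the sets $J^*$ for all but finitely many $J\in\mathcal J$, and on small neighborhoods of the endpoints of the exceptional gaps. This can be done so as to leave a nonzero measure. Everything said so far applies to this smaller measure, which we again call $\tau$. Now $F_\tau$ is bounded on the exceptional gaps. On the other gaps in $\mathcal J$ we have $\sup_JF'_\tau\le4\inf_JF'_\tau$, and hence
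\[
\sup_J|F_\tau|\le\inf_{J'}|F_\tau|+4|J|\inf_JF'_\tau.
\]
Together with (\ref{eq:halves}) and (\ref{eq:slope}), this shows that $F_\tau$ is integrable over the union of $\mathcal J$. In other words, $c\equiv1$.

Since $\theta$ only takes the values $0$ and $1$, we have $\sum_{j\ne p,q}|\xi_j-\theta|=|\sum_{j\ne p,q}\xi_j-n\theta|$. Thus (\ref{eq:rest}) implies that $\xi_j\equiv\theta\equiv\theta_\tau$ for every $j\ne q$. By Corollary \ref{cor:entropy}, $\tau\ll\mu_j$, and hence $\tau\perp\nu_j$, for these $n+1$ indices. Almost everywhere relative to $\tau$, the left side of (\ref{eq:balance}) is then at least $2$ and the right side is at most $1$. This is a contradiction.
\end{proof}

The factor $3$ in Theorem \ref{thm:classification} cannot be lowered either. Let
\[
O=\bigcup_{l\ge1}\{e^{it}:4^{-l}<|t|<2\cdot4^{-l}\}.
\]
Let $U$ be diagonal with eigenvalues at $1$ and at the left endpoints of the components of $O$, and let $V$ be diagonal with eigenvalues at their right endpoints, all multiplicities being equal to $N\ge1$. Then $K=\{1\}$, and condition (2) of Theorem \ref{thm:classification} holds with this $N$. A shift function of height $n$ equals $c+N$ on $O$ and $c$ elsewhere, for some constant $c$. The measure $\sigma_N$ is a multiple of $\delta_1$, and $F_{\delta_1}(e^{it})=-\cot(t/2)$. This function fails to be integrable over $O$, and over its complement, on each side of $1$. Therefore (\ref{eq:shift}) forces $c\ge N$ and $c+N\le n-N$. We conclude that $\rk(U,V)\ge3N$.

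\end{document}
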